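\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf #1}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\crr}{cr}
\DeclareMathOperator{\pcr}{pcr}
\DeclareMathOperator{\spn}{sp}

\title{The crossing number is linear in the pair-crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a graph can be drawn in the plane so that only $k$ pairs of
edges cross, each pair possibly many times. Sol\'e Pi showed that it then
has a drawing with $O(k^{3/2})$ crossings. We prove that $O(k)$ crossings
suffice.
\end{abstract}

In a \emph{drawing} of a graph $G$ in the plane, edges are simple arcs, two
edges share finitely many interior points and cross at each of them, and no
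three edges share an interior point. Counting the crossings and minimizing
over all drawings gives the \emph{crossing number} $\crr(G)$. Counting instead
the pairs of edges that cross, each pair once, gives the \emph{pair-crossing
number} $\pcr(G)\le\crr(G)$.

Pach and T\'oth \cite{PT} asked how these numbers are related and proved
$\crr(G)\le 2k^2$, where $k=\pcr(G)$. Valtr \cite{V} gained a logarithmic
factor. T\'oth \cite{T} brought in separators of string graphs and obtained
$O(k^{7/4}\log^{3/2}k)$. This was lowered to $O(k^{3/2}\log^2k)$ by
Matou\v{s}ek \cite{M}, to $O(k^{3/2}\log k)$ by Karl and T\'oth \cite{KT}, and
to $O(k^{3/2})$ by Sol\'e Pi \cite{S}.

For a graph with degrees $d_1,\dots,d_n$, Sol\'e Pi also proved
$\crr(G)=O((k+\sum d_i^2)\log n)$, improving on Kolman and Matou\v{s}ek
\cite{KM}. Fox, Pach and Suk \cite{FPS} gave a cubic bound for the local
version of the problem, and Gutowski et al.\ \cite{GJRW} showed that the two
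numbers agree for bipartite drawings in an annulus. We determine the order of
magnitude for all graphs.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ such that $\crr(G)\le C\pcr(G)$ for every
graph~$G$.
\end{theorem}

We redraw $G$ in phases, dividing a scale parameter $D$ by a constant in each
phase. An edge that crosses few others, compared to $D$, waits for a later
phase. The main step, Lemma~\ref{l:main}, reroutes the remaining edges along a
random sample of them. This leaves only a few unprocessed arcs, and so the
cost decays geometrically. Lemma~\ref{l:thin} makes this step cheap for the
waiting edges, and Lemma~\ref{l:restore} repairs the places where the sampling
fails. A single potential function pays for everything.

Rerouting one edge along another between two crossings is classical, and the
use of separators in this problem is due to T\'oth \cite{T}. The exchange of a
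sampled and an unsampled arc in Lemma~\ref{l:main} is in the spirit of the
sampling lemma of Karger, Klein and Tarjan \cite{KKT}.

\heading{Tools. }
A \emph{string graph} is an intersection graph of arcs in the plane. We use
the following separator theorem: \emph{every string graph with $m$ edges has a
set of $O(\sqrt m)$ vertices whose removal leaves no component with more than
two thirds of the vertices.} It was conjectured by Fox and Pach \cite{FP} and
proved up to a logarithmic factor in \cite{M}. Lee's proof \cite{L} of the
full statement had a gap; a complete proof is due to Davies,
Rz\k{a}\.zewski, Spalding-Jamieson and Walczak \cite{DRSW}.

\begin{lemma}\label{l:clusters}
For every $\eta>0$ there is $r$ such that every string graph with $n$ vertices
and maximum degree at most $\Delta$, $\Delta\ge1$, has a set $S$ of at most
$\eta n$ vertices whose removal leaves components (\emph{clusters}) of size at
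most $r\Delta$.
\end{lemma}

\begin{proof}
Separate recursively. When a component with $N>r\Delta$ vertices is separated,
charge $O(\sqrt{\Delta/N})$ to each of its vertices. The charges to one vertex
sum to $O(r^{-1/2})$.
\end{proof}

We also use the local lemma in the following form \cite[Thm.~1.1]{HSS}.
Consider events determined by independent random variables. Suppose that each
``bad'' event has probability at most $p$, and that every bad event, as well as
a further event $A$, shares variables with at most $1/(8p)$ bad events. Then
with positive probability no bad event occurs, and conditioning on this at
most doubles the probability of~$A$.

Let $f$ be a directed arc crossed by some curves, which are divided into
groups. The \emph{greedy rule} selects disjoint subarcs of $f$, called
\emph{stretches}, as follows. Walk along $f$. At the first crossing with one of
the curves, begin a stretch, and end it at the last crossing with the group of
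that curve. Then walk on in the same way. A stretch may be a single point. The
parts of $f$ outside the stretches are clean in the sense of the next lemma.

\begin{lemma}\label{l:clean}
Let $f$ be crossed by $N$ curves, and sample each of them independently with
probability~$q$. A \emph{clean arc} is a maximal subarc of $f$ that crosses no
sampled curve and starts at the beginning of $f$ or at the last crossing with
some sampled curve. The expected number of clean arcs crossing more than $t$
of the curves is at most $(1+qN)e^{-qt}$.
\end{lemma}

\begin{proof}
The curve defining the starting point must be sampled, and the next
$\lceil t\rceil$ distinct curves, which do not include it, must not be.
\end{proof}

\heading{Configurations and their potential. }
We choose constants in the following order, each sufficiently large or small
in terms of the previous ones: a large $K$, a small $c$, a large $Q$, the
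constants of Lemmas~\ref{l:ranks}--\ref{l:main}, a small $\delta$, and a large
$D_0$. We put $P=5KQ$. The notation $O(\cdot)$ hides absolute constants, and
$O_*(\cdot)$ may depend on all constants chosen before $\delta$. We always
have $D\ge D_0$.

A \emph{configuration} is a drawing of $G$ with the following data. Each edge
is \emph{dormant} or \emph{active}. An active edge is divided into finitely
many subarcs, each of which is a \emph{piece} or is \emph{dead}. Pieces and
dormant edges are called \emph{objects}. Crossings are weighted as follows.
\begin{itemize}
\item A crossing of two dead arcs has weight $\delta$.
\item A crossing of an object with a dead arc is a \emph{stub} and has weight~$1$.
\item The crossings of a dormant edge with the objects of another edge are
partitioned into \emph{links}. A link has weight $1/\delta$, however many
points it has. It is \emph{proper} if it has at least two.
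\item Crossings of two pieces have no weight.
\end{itemize}
The \emph{range} of a link between a dormant edge $g$ and an active edge $e$
is the smallest subarc of $e$ containing it. The range of a proper link is a
\emph{window}, \emph{owned} by $g$. The \emph{ply} of a point of $e$ is
$1/\delta$ times the number of windows on $e$ containing it.

For an object $h$, its \emph{degree} is the number of edges containing an
object that crosses $h$, and $b(h)$ is the total weight of the stubs and links
meeting $h$. For a piece $\varphi$ we further define:
\begin{itemize}
\item $a(\varphi)$, the number of active edges containing a piece that crosses $\varphi$;
\item $m(\varphi)$, the total weight of the stubs and links lying entirely on $\varphi$;
\item $\spn(\varphi)$, the number of windows containing $\varphi$;
\item $\omega(\varphi)$, which counts with weight $1/\delta$ the pairs of links
meeting $\varphi$ whose ranges intersect, and with weight $1$ the pairs of a
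link meeting $\varphi$ and a stub on $\varphi$ in its range.
\end{itemize}
A configuration is \emph{at scale $D$} if the following conditions hold.
\begin{enumerate}
\item[(C1)] Two dormant edges share at most one proper link. Windows on the
same edge with the same owner are disjoint.
\item[(C2)] Every piece has degree at most $2D$, has $b\le4PD$, and has ply at
most $KQD$ everywhere.
\item[(C3)] Every dormant edge has at most $\delta D$ proper links with other
dormant edges, and it has proper links with at most $D/(10K^2)$ edges altogether.
\end{enumerate}
It is \emph{finished at scale $D$} if, moreover, all pieces have degree at most
$D/K$ and ply at most $QD$, and all dormant edges have $b\le D/K$.

Put $z(\varphi)=\spn(\varphi)+\omega(\varphi)/D$. By (C2),
$z(\varphi)\le20\delta P^2D$. Let $l$ be the number of maximal runs of
consecutive pieces, let $\psi(x)=20x-\min(x,x^{3/2}D^{-1/2})$, and set
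\begin{align*}
B&=(\text{total weight})+\sum_{g\text{ dormant}}\psi(b(g)),\\
Y(u,\beta,\zeta)&=ul+\sum_{\varphi}
\Bigl(\bigl(u-m(\varphi)/P\bigr)_++\beta a(\varphi)+\zeta z(\varphi)\Bigr).
\end{align*}
Our two \emph{potentials} at scale $D$ are
\[
\Phi=B+Y(D,1,\delta^{-1/2}),\qquad
\Phi^*=B+Y(D/K,4K,\tfrac12\delta^{-1/2}).
\]
The second one is used at the end of a phase. The letters $u,\beta,\zeta$
refer to the potential in use, and the \emph{cost} of an operation is the
increase of that potential.

Whenever a redrawing makes an edge cross itself, we delete the loop. The
surviving subarcs of a piece are its \emph{remnants}. The following facts are
immediate from the definitions.
\begin{enumerate}
\item[(P1)] Deletions that do not split a piece increase none of $b,a,z$.
Deleting weight $w$ lowers the potential by at least $w/2$, since it adds at
most $w/P$ to the terms $(u-m/P)_+$. Every piece $\varphi$ that disappears
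lowers the potential by at least $\max(u,m(\varphi))$.
\item[(P2)] Splitting a piece, or replacing a subarc of an active edge by a dead
arc, costs at most $4u$, apart from new crossings and from an increase of at
most $2D$ in $\sum a(\varphi)$.
\item[(P3)] New crossings of total weight $w$ increase $B$ by at most $41w$.
\end{enumerate}

\heading{Burying. }
Let $\QQ$ be a set of pieces, or a single dormant edge. The components of the
crossing graph of $\QQ$ are called \emph{knots}. Suppose that we are given
disjoint stretches on active edges, which begin and end at crossings with
$\QQ$ and contain every point where a piece outside $\QQ$ crosses $\QQ$.
Suppose also that each stretch has a \emph{route}, a curve in $\bigcup\QQ$
joining its ends. To \emph{bury} $\QQ$ means the following.

Replace every stretch by a curve running along its route. Declare these curves
and the members of $\QQ$ dead; they are the \emph{new dead curves}. For each
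knot take a thin disc around a spanning tree of its union, where the tree
omits only short uncrossed segments. We keep the discs disjoint, and the new
dead curves run in parallel between the discs of consecutive pieces. Now treat
the discs one by one. Shortcut each new dead curve by a chord between its first
and last point in the disc. For each link meeting the knot, shortcut its
dormant edge outside $\QQ$ by a chord between the first and last surviving
point of the link on the knot. Two chords are drawn so that they cross at most
once, and only if their ends alternate. New crossings between dormant edges
become one-point links.

\begin{lemma}\label{l:bury}
A burial creates no proper link and no crossing on a piece, and so it preserves
{\rm(C1)--(C3)}. Let $n_\kappa$ be the number of new dead curves meeting a knot
$\kappa$, and let $b_\kappa$ be the sum of $b$ over the members of $\kappa$.
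The new crossings in the disc of $\kappa$ have weight at most
$\delta(n_\kappa+b_\kappa)^2$. If $\kappa$ is a single piece $\varphi$, their
weight is at most $\delta n_\kappa(n_\kappa+b_\kappa)+\omega(\varphi)$.
\end{lemma}

\begin{proof}
The pieces outside $\QQ$ no longer enter the discs. Give weight $1$ to dead
chords and $1/\delta$ to dormant ones. Then a crossing weighs $\delta$ times
the product of the weights of its chords, and this yields the first bound. For
a single piece, the chords of two links, or of a link and a stub, alternate
only if the pair is counted in $\omega(\varphi)$.
\end{proof}

Thus the cost of a burial consists of (P2) for each stretch and for each run of
pieces of $\QQ$, and (P3) for the new weight. From this we subtract, by (P1),
the gain from the pieces in $\QQ$ and inside the stretches.

Sometimes we add to the potential a term $\Xi\ge0$ that does not grow under
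deletions, grows by at most $MD$ when a piece is split (where $M\ge K$), and
grows by at most $u$ for each piece created by a promotion, as defined below.
A configuration is \emph{stable} if all dormant edges have $b\le u$ and no
burial lowers the potential, including $\Xi$, by $1$ or more.

\begin{lemma}\label{l:stable}
A configuration can be made stable without increasing the potential. In a
stable configuration, every piece crosses $O(KMD)$ pieces and every dormant
edge crosses $O(KM\delta D)$ pieces.
\end{lemma}

\begin{proof}
If a dormant edge $g$ has $b(g)>u$, we \emph{promote} it. That is, we make it
active and divide it into at most $3b(g)/u$ pieces, each carrying stubs and
one-point links of weight at most $u$. By (C3), the new pieces have degree at
most $D/(10K^2)+\delta u$, have $b\le2D$, and have ply at most $D$. Each costs
at most $3u$, and the new run costs $u$. The total is less than the term
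$\psi(b(g))$, which disappears.

A link between $g$ and an active edge also disappears. On that edge, this
raises $\sum a(\varphi)$ by at most $2$ plus the number of pieces in the window
of the link. The weight of the link and the drop of $\sum\spn(\varphi)$ pay for
this. The degrees of the old pieces do not change. Finitely many promotions and
burials now lead to a stable configuration.

Bury a single object $h$ of a stable configuration, using one stretch, from the
first to the last crossing, on each of the $j$ active edges whose pieces cross
$h$. Let $W$ bound the cost before gains are subtracted. All but $2j$ of the
pieces crossing $h$ disappear, so
\begin{equation}\label{e:deg}
\text{$h$ crosses at most $2j+(W+1)/u$ pieces.}
\end{equation}
For a piece we have $j\le 2D$ and $W=O(MD^2)$. For a dormant edge we have
$j\le\delta D$ and $W=O(M\delta D^2)$.
\end{proof}

\heading{Detours. }
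In our second operation a piece follows other objects, but nothing becomes dead.

\begin{lemma}\label{l:detour}
Let $\Lambda,L,s,\eta$ be positive constants with
$\sigma:=2(1+sL)e^{-s}\le1$, and let $t\ge s$. Suppose that every object
crosses at most $\Lambda D$ objects, and that $b\le D$ for all dormant edges.
Let $X$ be a set of pieces, and for $f\in X$ let $N_f$ be a set of at most $Lt$
objects crossing $f$. For an object $g$, let $n(g)$ count the $f\in X$ with
$g\in N_f$, let $n'(g)$ count the edges containing such an $f$, and put
\[
\mu(g)=\frac st\bigl(n'(g)+\sigma n(g)\bigr).
\]
Suppose that for every object $h$, the sum of $\mu(g)$ over $g=h$ and all $g$
crossing $h$ is at most $\eta D/2$. Let prices $\pi(g)\ge0$ be given. Then the
pieces of $X$ can be replaced by new pieces, namely remnants and \emph{copies}
of subarcs of objects, so that the following hold.
\begin{enumerate}
\item[\rm(i)] A remnant of $f$ meets at most $t+2$ members of $N_f$.
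\item[\rm(ii)] For every object $h$, at most $\eta D$ edges receive a copy of $h$
or of an object crossing~$h$.
\item[\rm(iii)] The total price of the copies, where a copy of $g$ has price
$\pi(g)$, is at most $2\sum_g\pi(g)\mu(g)$. The number of remnants is at most
$|X|$ plus the number of copies.
\item[\rm(iv)] Every link meeting a new piece lies entirely on it, and no window
contains a new piece.
\item[\rm(v)] Each new piece costs $O(PD)$. A copy of $g$ costs in addition
$\beta$ times the number of pieces crossing~$g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each edge $e$, form a set $R_e$ by taking every object independently with
probability $\tau=s/t$. For $f\in X$ on $e$, put $R_f=R_e\cap N_f$, unless some
clean arc of $f$ for this sample crosses more than $t$ members of $N_f$. By
Lemma~\ref{l:clean} this has probability at most $\sigma/2$. In that case, let
$R_f$ be an independent sample conditioned on having no such clean arc.

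Apply the greedy rule to $f$ and $R_f$, each object being a group. Replace each
stretch by a copy, drawn alongside, of the subarc of the object between the
same ends. A one-point stretch counts as a copy and just splits $f$. If an edge
receives several copies of one object, replace everything from the first to the
last of them by a single copy. This gives (i).

Say that $e$ \emph{picks} $g$ if $g\in R_f$ for some $f$ on $e$. If $j\ge1$
pieces $f$ of $e$ have $g\in N_f$, this has probability at most
$\tau(1+\sigma j)$. So the expected number of edges picking $g$ is at most
$\mu(g)$. Different edges act independently. By Chernoff's inequality, (ii),
with ``pick'' in place of ``receive'', fails for a given $h$ with probability at
most $e^{-\eta D/6}$. Each of these bad events, and each event ``$e$ picks
$g$'', shares variables only with the bad events of objects at bounded distance
in the crossing graph. There are polynomially many of those in $D$. The local
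lemma gives (ii) and (iii).

Split all old links at the ends of the new pieces. Every link of a copied object
with another dormant edge gives a new link on the copy. The at most two
crossings of a copy with the dormant edge that it follows become one-point
links. This gives (iv) and preserves (C1). It adds weight $O(KQD+PD)$ for each
new piece, and (v) follows.
\end{proof}

Two arcs of the new drawing can cross only if the old objects along which they
run coincide or cross. By (ii), degrees therefore grow by at most $\eta D+1$,
where a copy is compared with its original. A copy of a piece has no larger $b$
or ply than the piece. A copy of a dormant edge has $b\le2D$ and ply at most
$D$. We always apply the lemma to a stable configuration with
$\eta\le1/(20K^2)$, so (C3) is preserved.

\heading{Thinning out the windows. }
The next lemma passes to a new scale. The decrease of $\psi$ pays for it.

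\begin{lemma}\label{l:thin}
A configuration finished at scale $KD$ can be transformed into a configuration
at scale $D$ whose pieces have degree at most $\frac32D$ and ply at most $QD$,
and whose potential $\Phi$ is at most the original $\Phi^*$.
\end{lemma}

\begin{proof}
\emph{1. Subdividing.} A piece with $b>3PD$ has $m\ge b-2KQD\ge PD$. Walk along
it, cut off a part whenever that part reaches $m\ge PD$, and join the rest to
the last part. We get at most $4K$ parts, each with $m\ge PD$ and
$b\le2PD+D+3KQD\le3PD$.

Let $b_g\le D$ be the current value of $b(g)$ for a dormant edge $g$, and put
$\rho=\sum_gb_g^{3/2}D^{-1/2}$. Passing from scale $KD$ to $D$ lowers the sum of
the terms $\psi$ by at least $\rho/2$. Hence $\Phi^0:=B+Y(D,1,0)$ is at most the
original $\Phi^*$ minus $\rho/2$.

\emph{2. Firing.} To \emph{fire} a dormant edge $g$, take a thin disc around it.
Redraw each edge that has a proper link with $g$ as a chord of the disc, between
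the first and the last point of such links. On an active edge, the chord is
added to the piece in which it begins. New crossings of dormant edges with
objects become one-point links. Thus no piece is split, and windows only shrink.

For one unit of time, fire every $g$ with $b_g>0$ independently at the rate
\[
\lambda_g=\frac{c}{\delta\sqrt{b_gD}}\ \ge\ \lambda:=\frac c{\delta D}.
\]
Let $U$ be the total weight created, where a new crossing of two pieces also
counts $1/\delta$. A firing of $g$ redraws at most $\delta b_g$ edges, and each
creates weight at most $2b(g)$. Since $\sum_g(b(g)-b_g)_+\le2U$, we have
$\frac d{dt}\EE U\le2c\rho+4c\,\EE U$. So $\EE U\le4c\rho$ at the end.

Let $\Gamma$ be the weight of the stubs and links deleted from active edges,
plus $D$ times the number of deleted pieces. By (P1) and (P3), $\Phi^0$ changes
by at most $O(U)-\Gamma/4$.

\emph{3. Few overlaps survive.} Call a stub or link \emph{old} if it existed
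before the firing began. Let $N$ be the sum, over all windows, of the weight of
the other old stubs and links lying in the window. By (C1), an item lying in $j$
windows is deleted at rate at least $j\lambda$. Therefore
\begin{equation}\label{e:nested}
\int_0^1\EE N\,dt\le\EE\Gamma/\lambda .
\end{equation}
The number of pairs of a window and an old stub in it never increases, so
\eqref{e:nested} bounds its expected final value.

Let $V$ be the number of pairs of old links with intersecting ranges on an active
edge. It never increases. For a window $h$, let $\lambda_h$ be the rate of its
owner. Let $c_h$ be the maximum, over the two ends of $h$, of the number of other
windows that contain this end and have rate at least $\lambda_h$. Separating the
nested pairs from the others, we get $V\le\delta N+2\sum_hc_h$.

Among three intervals with a common point, one contains the intersection of the
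other two. For three windows, firing the owner of that one destroys the
intersection of the other two. Firing the owner of $h$ also destroys all
intersections with $h$. So $V$ decreases at rate at least
\[
\sum_h\lambda_h\Bigl(\frac13\binom{c_h}2+\frac{c_h}2\Bigr)
\ge\frac16\sum_h\lambda_hc_h^2\ge\frac{(V-\delta N)_+^2}{24\,T},
\qquad T:=\frac{\delta^2D\rho}{c}\ge\sum_h\frac1{\lambda_h}.
\]
Put $v=\EE V$. If $\delta\,\EE N\le v/2$ for at least half of the time, then
$(1/v)'\ge1/(96T)$ during that time, and so $v(1)\le192T$. Otherwise
$v(1)\le4\delta\int\EE N\,dt$. In both cases
\begin{equation}\label{e:V}
\EE V=O\bigl(\delta^2D(\rho+\EE\Gamma)/c\bigr)\quad\text{at the end.}
\end{equation}

For a piece $\varphi$, the number $\spn(\varphi)$ never increases, and $\varphi$
is deleted at rate at least $\lambda\spn(\varphi)$. So the indicator of its
survival times $\exp\int_0^t\lambda\spn(\varphi)$ is a supermartingale. Summing
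over the pieces that survive, we obtain
\begin{equation}\label{e:span}
\EE\sum_\varphi\bigl(e^{\lambda\spn(\varphi)}-1\bigr)\le\EE\Gamma/D .
\end{equation}

\emph{4. Accounting.} Make at most $4U/(PD)$ further splits so that every piece
carries new weight at most $PD$. Then (C2) holds, and the degrees are at most
$D+\delta PD$.

A pair counted in $\omega(\varphi)$ is of one of four kinds. It may involve a new
item; such pairs contribute at most $\delta KQD\cdot2U$ in total. It may involve a
window containing $\varphi$; these contribute at most $4PD\spn(\varphi)$. It may
be a window and an old stub. Or it consists of two old links, each with an end of
its range on $\varphi$, and such a pair is counted for at most two pieces. By
\eqref{e:nested}--\eqref{e:span},
$\EE\sum z(\varphi)=O_*(\delta(\rho+\EE\Gamma))$.

Let $X$ be the set of pieces with a point of ply greater than $QD$. Apart from
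the pieces arising from the last splits, a piece of $X$ either has
$\spn\ge\delta QD/2$, or contains ends of $\delta QD/2$ pairwise intersecting
windows. So \eqref{e:V} and \eqref{e:span} give
\[
\EE|X|=O\Bigl(\frac{\rho+\EE\Gamma}{c^2Q^2D}+\frac{c\rho}{PD}\Bigr).
\]
Let $\Xi=MD|X|$ with $M=C_KQ$, where $C_K$ depends only on $K$ and is specified
below. The expectation of $\Phi+\Xi$ exceeds the original $\Phi^*$ by at most
\[
-\frac\rho2-\frac{\EE\Gamma}4+O(C_Kc\rho)
+\Bigl(O\Bigl(\frac{C_K}{c^2Q}\Bigr)+O_*(\sqrt\delta)\Bigr)(\rho+\EE\Gamma)\le0 .
\]
Fix an outcome that does at least as well as the expectation.

\emph{5. Lowering the ply.} Make the configuration stable for $\Phi+\Xi$. Apply
Lemma~\ref{l:detour} to $X$, where $N_f$ consists of the dormant edges crossing
$f$, and $t=\delta QD-2$, $L=21K$, $s=s(K)$, $\eta=1/(20K^2)$. By
Lemma~\ref{l:stable}, $n(g)=O_*(\delta D)$, so $\mu(g)=O_*(1)$. Every object
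crosses at most $4P\delta D$ dormant edges, so the hypothesis holds.

With unit prices, we get at most $4sL|X|$ copies. The cost is $O(sLPD|X|)$, which
is at most $\Xi$ for a suitable $C_K$. By (i), (iv) and (C1), the remnants have
ply at most $(t+2)/\delta=QD$.
\end{proof}

\heading{Restoring the degree bound. }
The main step will give most pieces a small degree. Here we deal with the
exceptions. We use the potential $\Phi^*$, and the ply is at most $QD$ throughout.

An \emph{$\eps$-ranking} assigns a nonnegative integer rank to every piece.
Remnants inherit their ranks, and pieces of positive rank are \emph{bad}. We
require that for each piece $\varphi$, at most $\eps D$ edges contain a bad piece
that crosses $\varphi$ and has rank at least that of $\varphi$. We also require
that every dormant edge has proper links with at most $\eps D/2$ edges. Let $X$ be
the set of bad pieces. Let $y$ be the number of pairs $(\varphi,e)$ such that
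$\varphi$ is a piece outside $X$ and $e$ is an edge with a piece of $X$ crossing
$\varphi$. The \emph{excess} is $E=D|X|+y$.

\begin{lemma}\label{l:ranks}
For all $\eps'\in(0,1/(100K^2)]$ and $M'\ge1$ there is $M$ such that the following
holds for all sufficiently small $\eps$. A configuration with an $\eps$-ranking and
degrees at most $(2-\eps')D$ can be transformed into one with an $\eps'$-ranking
using only ranks $0$ and $1$, so that the new $\Phi^*+M'E$ is at most the old
$\Phi^*+ME$. The maximum degree grows by at most $\eps'D$. Pieces of rank $0$ have
degree at most $\eps'D$ plus the larger of $D/(2K)$ and the old maximum degree in
rank~$0$. If all ranks were at most $1$, then no bad piece remains.
\end{lemma}

\begin{proof}
Let $M$ be large and $\eps\le1/(KM)$. Make the configuration stable with $\Xi=ME$,
giving rank $0$ to promoted pieces; the ranking remains valid. Every object now
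crosses $O(KMD)$ objects. The burial of a piece of rank $0$ splits at most $\eps D$
bad pieces, and any other split raises $\Xi$ by at most $M\eps D$. So
\eqref{e:deg} shows that a piece of rank $0$ crosses only $O(K^2D)$ pieces.

Apply Lemma~\ref{l:detour} to $X$, where $N_f$ consists of the pieces of smaller
rank crossing $f$, and $t=D/(2K)$, $L=O(K^2M)$, $s=\sqrt M$, $\eta=\eps'/4$. Then
$\sigma$ is smaller than any fixed power of $1/M$. We have $n'(g)\le\eps D$ and
$n(g)=O(KMD)$, so the hypothesis holds for large $M$ and small~$\eps$.

Give rank $1$ to the copies of bad pieces, and rank $0$ to all other pieces. By
(ii), this is an $\eps'$-ranking. A remnant of a bad piece has degree at most
$t+2+\eps D+4P\delta D+\eta D$, and the assertions about degrees follow.

It remains to bound the cost plus $M'$ times the new excess. For a remnant, and
for a copy of a piece of rank $0$, this is at most $C'D$. For a copy of a bad piece
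it is at most $C'MD$. Here $C'$ depends on $K,P,M'$ but not on $M$. The sum of
$n'(g)$ is at most $y$ over the pieces of rank $0$, and at most $\eps D|X|$ over the
bad pieces. The sum of all $n(g)$ is $O(KMD|X|)$. So by (iii), the total is
$O\bigl(C'K^2\sqrt M(1+\eps M+\sigma M^2)E\bigr)\le ME$.
\end{proof}

\begin{lemma}\label{l:restore}
There is $M$ such that for every sufficiently small $\eps$ there is $C_\eps$ with
the following property. Suppose that all pieces have degree at most $\frac32D$ and
ply at most $QD$, and that every dormant edge has proper links with at most
$\delta D$ edges. Let $X$ be the set of pieces of degree greater than $\eps D$, and
define $y$ as above. Then the configuration can be finished at scale $D$ at cost at
most $My+C_\eps D|X|$.
\end{lemma}

\begin{proof}
We first produce an $\eps$-ranking. The pieces outside $X$ get rank $0$. Put
$X_1=X$, and proceed in rounds $i=1,2,\dots$ until $X_i$ is empty.

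While some piece of $X_i$ crosses more than $10D$ pieces of $X_i$, bury it, with one
stretch per edge. Remnants of pieces of $X_i$ stay in $X_i$. Each such burial costs
$O(KD^2)$ and lowers $|X_i|$ by at least $6D$.

Then apply Lemma~\ref{l:clusters} to the crossing graph of $X_i$, obtaining a set
$S$. Let $\QQ$ contain each piece of $X_i\setminus S$ independently with probability
$q=\theta/D$. On every active edge, apply the greedy rule to the crossings of its
pieces outside $\QQ$ with $\QQ$, the groups being the knots. Route each stretch
within its knot, and bury $\QQ$. Let $X_{i+1}$ consist of the remnants of pieces of
$X_i$ that cross more than $\eps D$ pieces of $X_i$, as they were before this burial.
The other remnants of pieces of $X_i$ get rank $i$.

At most $20\eta|X_i|/\eps$ pieces of $X_i$ cross more than $\eps D/2$ pieces of $S$.
Every remnant lies in a clean arc of its piece, so Lemma~\ref{l:clean} gives
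\[
\EE|X_{i+1}|\le(1+10\theta)\bigl(e^{-\theta\eps/2}+20\eta/\eps\bigr)|X_i|
\le|X_i|/10
\]
for large $\theta$ and small $\eta$. A knot with $j$ pieces has at most $2jD$
stretches and creates weight $O(\delta j^2P^2D^2)$. Each knot lies in a cluster, so
$\EE\sum j^2\le q|X_i|(1+10r\theta)$. Hence some outcome has
$|X_{i+1}|\le|X_i|/2$, has $O(\theta|X_i|)$ stretches, and costs at most $D|X_i|$
times a constant depending on $\eps$.

Summing over the rounds, we get an $\eps$-ranking. The cost, and the amount by which
the excess exceeds the original $y$, are at most $D|X|$ times a constant depending
on~$\eps$.

Now apply Lemma~\ref{l:ranks} twice. The second application has $\eps'=1/(100K^2)$
and $M'=1$. The constants $\eps$ and $M$ that it requires serve as $\eps'$ and $M'$
in the first. No bad piece remains, and all degrees are at most $D/K$. Finally,
promote all dormant edges with $b>D/K$.
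\end{proof}

\heading{Rerouting along a random sample. }

\begin{lemma}\label{l:main}
A configuration at scale $D$ whose pieces have degree at most $\frac32D$ and ply at
most $QD$ can be transformed into one that is finished at scale $D$, and whose
potential $\Phi^*$ is at most the original $\Phi$.
\end{lemma}

\begin{proof}
Make the configuration stable for $\Phi$, with $\Xi=0$, and write $Y=\Phi-B$. Note
that $\sum\omega(\varphi)\le\sqrt\delta DY$. Let $H$ be the crossing graph of the
pieces. Burying a piece $\varphi$ with $a(\varphi)\ge1$ costs
$O(a(\varphi)D+\omega(\varphi))$. So by \eqref{e:deg}, its degree in $H$ is
$O(a(\varphi)+\omega(\varphi)/D)$. Thus $H$ has $O(Y)$ edges and maximum degree at
most $C_0D$, for an absolute constant~$C_0$.

\emph{1. Units.} Call a piece \emph{heavy} if $m\ge PD/2$. Each of the at most
$2Y/D$ other pieces forms a \emph{unit} on its own. There are $O(Y/D)$ maximal runs
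of heavy pieces. We divide them into units whose $H$-degrees sum to at most $2C_0D$,
and to at least $C_0D$ except for the last unit of a run. The number of units is
$n=O(Y/D)$. They form a string graph of maximum degree at most $2C_0D$.

For a unit $f$ and a set $T$ of other units, consider each component of the crossing
graph of $T$, and count the pieces of $f$ from the first to the last one crossing that
component. Let $\ell(f,T)$ be the maximum of these counts, and write $\ell(f,g)$ for
$\ell(f,\{g\})$. We claim that
\begin{equation}\label{e:ell}
\sum_{f,g}(\ell(f,g)-2)_+=O(Y/P),\qquad\text{and hence}\qquad
\sum_{f,g}\ell(f,g)=O(Y).
\end{equation}
Indeed, consider burying a unit $g$ crossed by $j\ge1$ units, with one stretch on each
of them. All knots are single pieces, and the dead curve of $g$ itself is paid for by
the disappearance of its pieces. Stability and Lemma~\ref{l:bury} give
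\[
\frac{PD}2\sum_f(\ell(f,g)-2)_+
=O\Bigl(jD+\sum_{\varphi\subseteq g}\omega(\varphi)+\delta PD\sum_f\ell(g,f)\Bigr).
\]
Summing over $g$ yields \eqref{e:ell}, because $\delta$ is small.

\emph{2. The sample.} Take $M$ from Lemma~\ref{l:restore}. Choose, in this order,
small $\eps$ and $\xi$, large $\theta$, small $\eta$, and large $J$. Apply
Lemma~\ref{l:clusters} to the units, obtaining $S$. Let $R$ contain each unit outside
$S$ independently with probability $q$.

For $f\notin S$, let $c_f$ be the number of components of $R\setminus\{f\}$ crossing
$f$. The expected number of components of $R$ is nonnegative, vanishes for $q=0$, and
has derivative $\sum_f(1-\EE c_f)$ with respect to $q$. Integrating from $0$ to
$2\theta/D$ shows that we can fix $q\in[\theta/D,2\theta/D]$ with
$\sum_f\EE c_f\le2n$.

Call a set of units \emph{small} if its size plus the number of edges of $H$ between its
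units is at most $J$. For $f\notin S$, let $R_f$ be the part of $R$ in the cluster of
$f$. A cluster has $O(rD)$ units. So for large $J$, Markov's inequality shows that
$R_f\cup\{f\}$ is small with probability at least $1-\eta$. If the sample in a cluster
is not small, we discard it. Let $\QQ$ be the set of pieces of the sampled units that
are retained.

Call $f\notin S\cup R$ \emph{regular} if $R_f\cup\{f\}$ is small. The first stretch on a
regular $f$ goes from the first to the last crossing with a component of $R_f$ attaining
$\ell(f,R_f)$. From its two ends we apply the greedy rule outwards, the groups being the
components. This gives at most $2c_f$ stretches and uses each component at most twice.
Each stretch is routed along a simple path of units in its component.

On any other unit that is not retained, we apply the greedy rule with each retained unit
as a group, and we route each stretch along that unit. Then we bury $\QQ$.

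\emph{3. What remains.} The number of sampled units crossing a given unit has second
moment $O(\theta^2)$. By the Cauchy--Schwarz inequality, the irregular units, including
those in $S$, have $O(\sqrt\eta\,\theta n)$ stretches in expectation. So the expected
number of all stretches and sampled units is $O(n)$.

Call the parts of the unburied units outside the stretches \emph{gaps}. Let $\Sigma$ be
the number of pairs of a gap and a unit crossing it. If $f\notin S$ and the sample of its
cluster is retained, then each gap of $f$ lies in a clean arc for one of the two
directions of $f$. We apply Lemma~\ref{l:clean} with $t=\xi D$ to these gaps and the
units outside $S$. The pairs involving $S$ or a cluster with a discarded sample are
bounded trivially, using that a unit has $O(\theta)$ gaps in expectation. This gives
\[
\EE\Sigma=O\bigl((\xi+\theta e^{-\theta\xi}+\theta\eta)\,nD\bigr)=O(\xi Y).
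\]

A unit $g$ crossing a gap of $f$ crosses at most two pieces of the gap besides inner
ones. Over all gaps of $f$, there are at most $(\ell(f,g)-2)_+$ such inner pieces. So
after the burial,
\[
\sum a(\varphi)\le2\Sigma+O(Y/P).
\]

Next we bound the quantities $|X|$ and $y$ of Lemma~\ref{l:restore}. A piece of $X$
crosses more than $\eps D/2$ units. At most $2\Sigma/(\eps D)$ gaps contain such a piece,
and each contains at most $4C_0/\eps$ of them. So $|X|=O(\Sigma/(\eps^2D))$. To bound $y$,
choose for each old piece one remnant outside $X$, if there is one. The chosen remnants
contribute at most $C_0D|X|$ together. The other remnants outside $X$ contribute at most
$\eps D$ each, and there are no more of them than stretches.

\emph{4. The new weight.} Let $I$ be the sum, over all routes, of the number of pieces
visited. The sample of one cluster meets $O_*(D)$ new dead curves, and at most $2J$ of its
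pieces lie in knots with more than one piece. By Lemma~\ref{l:bury}, the new weight is at
most
\[
O_*\bigl(\delta D(I+|\QQ|)+\delta D^2|R|\bigr)+\sum_{\varphi\in\QQ}\omega(\varphi).
\]
The terms with $|R|$ and $\omega$ have expectation $O_*(\sqrt\delta\,Y)$. By
\eqref{e:ell}, the irregular units contribute $O(qY)$ to $\EE I$.

The regular routes may be long, and we charge them to deleted pieces by an exchange
argument. Suppose that a route of a regular $f$ runs along $g\in R_f$, and put
$T=R_f\cup\{f\}$. It enters and leaves $g$ at crossings with units that lie in the same
component of $T\setminus\{g\}$, since they are connected through the rest of the route and
$f$. So it visits at most $\ell(g,T\setminus\{g\})$ pieces of $g$.

Fix a cluster, and for the moment let $R$ denote its sample. Put
$F(g,T)=\ell(g,T\setminus\{g\})$ if $T$ is small, and $F(g,T)=0$ otherwise. The regular
units of the cluster contribute to $\EE I$ at most twice
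\begin{align*}
\EE\sum_{f\notin R}\sum_{g\in R}F(g,R\cup\{f\})
&=\frac{1-q}q\,\EE\sum_{f\in R}\sum_{g\in R\setminus\{f\}}F(g,R)\\
&\le J\,\frac{1-q}q\,\EE\sum_{g\in R}F(g,R)
=J\,\EE\sum_{g\notin R}F(g,R\cup\{g\}).
\end{align*}
The last sum is the sum of $\ell(g,R)$ over the regular units $g$, and the first stretch of
such a unit contains at least $\ell(g,R)-2$ whole pieces.

Let $Z$ be the number of pieces that disappear in the burial, including those of $\QQ$. We
have shown that $\EE(I+|\QQ|)=O_*(\EE Z+Y/D)$. The disappearing pieces lower $\Phi^*$ by at
least $ZD/K$. So the expected cost of the new weight, minus this gain, is at most
$O_*(\sqrt\delta\,Y)$.

\emph{5. The total.} Before the burial, the part of $\Phi^*$ other than
$4K\sum a(\varphi)$ is at most $B+Y/2$. Each stretch and each retained unit adds at most
$4D/K$ to it, which is $O(Y/K)$ in expectation altogether. After the burial we apply
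Lemma~\ref{l:restore}. The final $\Phi^*$ has expectation at most
\[
B+\frac Y2+O\Bigl(\frac1K+\frac KP+M\eps
+\xi\Bigl(K+\frac{M+C_\eps}{\eps^2}\Bigr)\Bigr)Y+O_*(\sqrt\delta)\,Y .
\]
Since $K/P=1/(5Q)$, our order of choosing the constants makes this at most $B+Y=\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take a drawing with $k=\pcr(G)$ crossing pairs. Make all edges dormant, with one link for
each crossing pair. For large $j$, this configuration is finished at scale $K^jD_0$, and it
has $\Phi^*\le41k/\delta$. Applying Lemmas~\ref{l:thin} and~\ref{l:main} alternately, we
reach a configuration at scale $D_0$ with $\Phi^*\le41k/\delta$. We make it stable.

From now on, implicit constants may depend on all our constants. There are $O(k)$ stubs and
dead crossings, and only $O(k)$ objects are crossed at all. Every object carries $O(1)$
stubs and crosses $O(1)$ other objects. Turn each crossed dormant edge into a single piece,
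and color the crossed pieces with $O(1)$ colors so that crossing pieces get different colors.

For one color after another, bury all remnants of the pieces of that color, applying the
greedy rule to each other piece. All knots are single pieces. If the crossing graph of the
pieces has maximum degree $\Delta$ before a round, then each piece gets at most $\Delta+1$
remnants, and the maximum degree afterwards is at most $\Delta(\Delta+1)$. So each of the
$O(1)$ rounds creates $O(k)$ crossings. In the end every crossing is dead, and there are
$O(k)$ of them.
\end{proof}

\heading{Remark. }
The constant $C$ obtained in this way is enormous, and the proof does not decide whether one
can take $C=1$. Apart from Lemma~\ref{l:clusters}, we used only that thin neighborhoods of
arcs and trees are discs. The separator theorem of \cite{DRSW} holds for intersection graphs
of arcs on any fixed surface. So the same proof bounds the crossing number on a surface
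linearly in the pair-crossing number on that surface, with a constant depending on the
surface.

\end{document}
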